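\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\e}{\mathbb{E}}
\newcommand{\rz}{\mathbb{R}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\px}{\mathcal{P}}
\newcommand{\qx}{\mathcal{Q}}
\newcommand{\fx}{\mathcal{F}}
\newcommand{\gx}{\mathcal{G}}
\newcommand{\kx}{\mathcal{K}}
\newcommand{\si}{\sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}{\operatorname{av}}
\newcommand{\GS}{\mathrm{GS}}

\begin{document}
\title{The Parisi formula for the mixed $p$-spin glass\\ on an arbitrary configuration space}
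\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a Parisi formula for the mixed $p$-spin glass on an arbitrary configuration space, at positive and at zero temperature. If a group of isometries acts transitively on the space, we show that Guerra's replica symmetry breaking bound is asymptotically sharp. Besides the cube and the sphere, this covers orthogonal groups, Grassmannians and all binary linear codes. On a general space the bound can fail to be sharp. We show that it becomes sharp once the space is cut into a bounded number of pieces, each with its own order parameter. The proof uses neither the cavity method nor ultrametricity.
\end{abstract}

\section{Introduction}\label{sec:intro}

For integers $N,d\ge1$, write $S_N^d=\{\si\in\rz^d:|\si|^2=N\}$. Fix a mixture
\[
\xi(x)=\sum_{p\ge2}c_p^2x^p,\qquad 0<\sum_{p\ge 2}2^pc_p^2<\infty,
\]
and let $H_N$ be the centered Gaussian field on $S_N^d$ with
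\[
\e[H_N(\si)H_N(\tau)]=N\xi\big(\langle\si,\tau\rangle/N\big).
\]
The inverse temperature is absorbed in $\xi$. By a \emph{configuration space} we mean any nonzero finite Borel measure $P$ on $S_N^d$. Its free energy is
\[
F_N(P)=\frac1N\,\e\log\int e^{H_N(\si)}P(d\si).
\]
For $d=N$, the uniform measures on $\{\pm1\}^N$ and on $S_N^N$ give the Ising and the spherical mixed $p$-spin models.

Let $\zeta$ be a finitely supported probability measure on $[0,1]$, and put $\zeta(s)=\zeta([0,s])$. Let $\Phi$ be the solution on $[0,1]\times\rz^d$, given by the Cole--Hopf transformation, of
\begin{equation}\label{eq:pde}
\partial_s\Phi+\frac{\xi''(s)}2\big(\Delta\Phi+\zeta(s)|\nabla\Phi|^2\big)=0,\qquad \Phi(1,y)=\log\int e^{\langle\si,y\rangle}P(d\si).
\end{equation}
The Parisi functional of $P$ is
\begin{equation}\label{eq:parisi}
\px_N(P,\zeta)=\frac1N\Phi(0,0)-\frac12\int_0^1s\xi''(s)\zeta(s)\,ds .
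\end{equation}
It depends on $P$ only through the response of $P$ to linear fields. We write $P|_A$ for the restriction of $P$ to $A$, not normalized, and give the zero measure the value $-\infty$. For convex $\xi$, Guerra's interpolation \cite{Gue} shows that $F_N(P)\le\px_N(P,\zeta)$, whatever $P$ is. Our purpose is to find the matching formula in the same generality.

\begin{theorem}\label{thm:main}
For every $\eps>0$ there is $n_0$ with the following property. For each $n\ge n_0$ there is $N_0=N_0(\xi,\eps,n)$ such that, for all $N\ge N_0$, all $d$ and every configuration space $P$ on $S_N^d$,
\[
\Big|F_N(P)-\inf_{A_1,\dots,A_n}\ \max_{1\le i\le n}\ \inf_\zeta\ \px_N(P|_{A_i},\zeta)\Big|\le\eps,
\]
where the first infimum is over partitions of $S_N^d$ into $n$ Borel sets, possibly empty.
\end{theorem}

The partition cannot be omitted; see Example \ref{ex:union}. It can be omitted when all configurations look alike. Call $A\subset S_N^d$ \emph{homogeneous} if it is an orbit of a closed subgroup of $O(d)$. Such a set carries a unique invariant probability measure.

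\begin{theorem}\label{thm:hom}
For every $\eps>0$ there is $N_0=N_0(\xi,\eps)$ such that, for all $N\ge N_0$, all $d$ and every homogeneous set in $S_N^d$, the invariant probability measure $P$ satisfies
\[
\big|F_N(P)-\inf_\zeta\px_N(P,\zeta)\big|\le\eps .
\]
\end{theorem}

On the cube, Theorem \ref{thm:hom} is the formula predicted by Parisi \cite{Par}. It was proved by Talagrand \cite{TalA} for even mixtures, and by Panchenko \cite{Pan14} for all mixtures, using ultrametricity \cite{Pan13} and the cavity scheme of \cite{ASS}. The sphere was treated by Talagrand \cite{TalB} and Chen \cite{Che}, and later constructively by Huang and Sellke \cite{HS}. Further spaces were added one family at a time, among them products of a fixed single-site measure \cite{Pan18} and products of spheres \cite{BS}. The generalized random energy model (GREM), whose configurations are the leaves of a tree, was solved by other means \cite{BK}. Every earlier proof of the lower bound that we know relies on a product structure, on a tree structure, or on computations special to the sphere. To our knowledge, Theorems \ref{thm:main} and \ref{thm:hom} are the first results that need none of these.

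One reason to want this generality is that the pattern of replica symmetry breaking (RSB) depends strongly on the space. At zero temperature, Auffinger and Zeng \cite{AZ} found spherical models with exactly two steps of RSB; see \cite{AZh,Zho} for later classifications. On the cube the number of steps at zero temperature is always infinite \cite{ACZ}, although every finite number occurs at positive temperature \cite{AL1}. On a space such as the orthogonal group, the first obstacle to a study of this kind was the lack of a variational formula. We now state one at zero temperature.

For $A\subset S_N^N$, let $\GS_N(A)=N^{-1}\e\sup_{\si\in A}H_N(\si)$. For a nondecreasing step function $\gamma:[0,1)\to[0,\infty)$, define $\qx_N(A,\gamma)$ by \eqref{eq:pde} and \eqref{eq:parisi}, with $\gamma(s)$ in place of $\zeta(s)$ and with terminal condition
\[
\Phi(1,y)=\sup_{\si\in A}\langle\si,y\rangle .
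\]

\begin{corollary}\label{cor:gs}
For every $\eps>0$ and every sufficiently large $K$, there are $n$ and $N_0$ such that, for all $N\ge N_0$ and every nonempty compact $A\subset S_N^N$,
\[
\Big|\GS_N(A)-\inf_{A_1,\dots,A_n}\ \max_{1\le i\le n}\ \inf_{\gamma\le K}\qx_N(A_i,\gamma)\Big|\le\eps,
\]
where the first infimum is over Borel partitions of $A$. If $A$ is homogeneous, then also
\[
\big|\GS_N(A)-\inf_{\gamma\le K}\qx_N(A,\gamma)\big|\le\eps .
\]
\end{corollary}

The ground state formula was known for the cube \cite{AC17} and for the sphere \cite{CS,JT17}. Corollary \ref{cor:gs} gives the expected supremum of a Gaussian polynomial over any compact subset of the sphere, with the exact leading constant, in terms of linear Gaussian suprema. Since the space is arbitrary, these are statements about each large $N$, and a limit need not exist (see Remark \ref{rem:limit}). We do not analyze the minimizers on the new spaces, and the following is left open.

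\begin{question}
Which patterns of replica symmetry breaking occur at zero temperature on the orthogonal group, or on Grassmannians of proportional rank?
\end{question}

The main step of the proof is a concentration estimate for the overlap in Guerra's interpolating system. The estimate holds for every $P$, and at every point of the interpolation with no averaging over a perturbation. It rests on two facts. First, the cascade fields localize the Gibbs measure, which removes the thermal fluctuations of the overlap at a given level. Second, conditionally on a Gibbs sample $\si$, all the Gaussian variables of the system have a jointly strongly log-concave law. This holds because the cascade parameters increase. What remains of the overlap is therefore a function of $\si$. We sort the configurations by the value of this function and let each class follow its own interpolation path.

Several ingredients are borrowed. The interpolating system and its Hamilton--Jacobi interpretation are due to Guerra \cite{Gue} and Mourrat \cite{Mou21,Mou22}; in \cite{Mou21} the overlap is controlled through ultrametricity, at special values of the parameters. Adapting the path to the overlap is an idea of Barbier and Macris \cite{BM} in Bayesian inference, a setting in which Chen, Mourrat and Xia \cite{CMX} handle non-product priors. The diffusion in Section \ref{sec:conc} is that of \cite{AC15,JT16}, and the bound on its covariance is in the spirit of stochastic localization \cite{Eld}. The conditional log-concavity is an elementary observation, and we claim no priority for it. For even Ising models, Aronow and Lopatto \cite{AL2} recently identified the overlap structure without a perturbation.

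Section \ref{sec:system} introduces the interpolating system, and Section \ref{sec:conc} proves the concentration estimate. Theorems \ref{thm:main} and \ref{thm:hom} are proved in Section \ref{sec:proofs}. Examples and the proof of Corollary \ref{cor:gs} are in Section \ref{sec:examples}.

\section{The interpolating system}\label{sec:system}

Until the end of Section \ref{sec:proofs} we assume that $\xi$ is a polynomial. Then $H_N(\si)=\langle g,\varphi(\si)\rangle$, where $g$ is a finite-dimensional standard Gaussian vector and $\varphi(\si)=(c_pN^{(1-p)/2}\si^{\otimes p})_p$. Put $\theta(x)=x\xi'(x)-\xi(x)$. By convexity of $\xi$ on $[0,1]$,
\begin{equation}\label{eq:tangent}
\xi'(r)x-\xi(x)\le\theta(r)\qquad\text{for } x,r\in[0,1].
\end{equation}
The left side is $2\xi'(1)$-Lipschitz in $x\in[-1,1]$. Hence
\begin{equation}\label{eq:tangent2}
\xi'(r)R-\xi(R)\le\theta(r)+2\xi'(1)|R-x|\qquad\text{for } R\in[-1,1],\ x,r\in[0,1].
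\end{equation}

Fix $k\ge2$. Sequences are indexed by $j=0,\dots,k-1$, functions act on them termwise, and $\av_j$ denotes the average over $j$. Let $\kx$ be the cone of nonnegative nondecreasing sequences. For $t\in[0,1]$ and $q\in\kx$, set
\[
a=\sqrt t,\qquad b_j=\sqrt{q_j-q_{j-1}}\quad(q_{-1}=0).
\]
Let $z_0,\dots,z_{k-1}$ be independent standard Gaussian vectors in $\rz^d$, independent of $g$. Write $\omega=(g,z_0,\dots,z_{k-1})$ and $\fx_j$ for the $\sigma$-field generated by $g,z_0,\dots,z_j$. Define
\[
U(\si,\omega)=aH_N(\si)+\sum_jb_j\langle z_j,\si\rangle,\qquad X_{k-1}=\log\int e^{U(\si,\omega)}P(d\si),
\]
and recursively
\begin{equation}\label{eq:rec}
X_{j-1}=\frac kj\log\e_{z_j}\exp\Big(\frac jkX_j\Big),\qquad j=k-1,\dots,1.
\end{equation}
The interpolating free energy is
\[
f(P;t,q)=\frac1N\e X_0-\frac{t\xi(1)+q_{k-1}}2 .
\]
It is nondecreasing in the measure $P$. For $r\in\kx\cap[0,1]^k$ let $\zeta_r=\av_j\delta_{r_j}$. Then
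\begin{equation}\label{eq:ends}
F_N(P)=f(P;1,0)+\frac{\xi(1)}2,\qquad \px_N(P,\zeta_r)=f(P;0,\xi'(r))+\frac{\xi(1)}2+\frac12\av_j\theta(r_j).
\end{equation}
To see the second identity, note that \eqref{eq:rec} is the Cole--Hopf solution of \eqref{eq:pde} on $[r_0,r_{k-1}]$. The interval $[r_{k-1},1]$ adds the constant $N(\xi'(1)-\xi'(r_{k-1}))/2$, because $|\si|^2=N$. Thus $\Phi(0,0)/N=f(P;0,\xi'(r))+\xi'(1)/2$. Finally, $\int_0^1s\xi''(s)\zeta_r(s)\,ds=\theta(1)-\av_j\theta(r_j)$.

We next define a law $\bP$ for the pair $(\si,\omega)$. Under $\bP$, the pair $(g,z_0)$ is standard Gaussian. For $j\ge1$, given $\fx_{j-1}$, the vector $z_j$ has density $\exp(\frac jk(X_j-X_{j-1}))$ with respect to the standard Gaussian law. Given $\omega$, the point $\si$ has law $e^{U-X_{k-1}}dP$. Multiplying these densities, we find
\begin{equation}\label{eq:joint}
\bP(d\si,d\omega)\ \propto\ \exp\Big(-\frac{|\omega|^2}2+U(\si,\omega)-\av_jX_j(\omega)\Big)P(d\si)\,d\omega .
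\end{equation}
For every $\si$, this formula defines the conditional law of $\omega$ given $\si$. We write $\bE_\si$ for expectation under it. Given $(\si,\omega)$, let $\tau^j$ be drawn from the conditional law of $\si$ given $\fx_j$, and define the \emph{overlap at level $j$} by
\[
R_j=\langle\si,\tau^j\rangle/N .
\]
Differentiating \eqref{eq:rec} shows that, in the variables $g,z_0,\dots,z_j$,
\begin{equation}\label{eq:grad}
\nabla X_j=\bE[\nabla_\omega U\mid\fx_j].
\end{equation}
In particular, $X_j$ is a Lipschitz function of $\omega$ with constant $\sqrt{N(\xi(1)+q_j)}$.

\begin{lemma}\label{lem:cond}
The following hold for every $\si$.
\begin{enumerate}
\item[(i)] If $u(\omega)$ is $\ell$-Lipschitz, then $\bE_\si(u-\bE_\si u)^2\le\ell^2$ and $\bE_\si e^{u-\bE_\si u}\le e^{\ell^2/2}$.
\item[(ii)] We have
\[
\bE_\si H_N(\si)=aN\big(\xi(1)-\av_j\bE_\si\xi(R_j)\big),\qquad \bE_\si\langle z_l,\si\rangle=b_lN\Big(1-\frac1k\sum_{j\ge l}\bE_\si R_j\Big).
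\]
\end{enumerate}
\end{lemma}

\begin{proof}
The function $X_{k-1}$ is convex in $\omega$, and by H\"older's inequality \eqref{eq:rec} preserves convexity. Since $U$ is linear in $\omega$, the conditional density in \eqref{eq:joint} has the form $\exp(-|\omega|^2/2-V)$ with $V$ convex. Any such law satisfies the Poincar\'e and logarithmic Sobolev inequalities with the Gaussian constants \cite{BL}, \cite[Chapters 4 and 5]{BGL}. Together with Herbst's argument, these give (i).

The gradient of the conditional density integrates to zero, so $\bE_\si\omega=\nabla_\omega U-\av_j\bE_\si\nabla X_j$. Take the inner product of the $g$-component with $\varphi(\si)$, and of the $z_l$-component with $\si$. Now (ii) follows from \eqref{eq:grad}, since $X_j$ does not depend on $z_l$ for $j<l$.
\end{proof}

The derivatives of $\e X_0$ in $a$ and $b_l$ are $\bE H_N(\si)$ and $\bE\langle z_l,\si\rangle$. By Lemma \ref{lem:cond}(ii), when $a$ and all $b_l$ are positive,
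\begin{equation}\label{eq:deriv}
\partial_tf=-\frac12\av_j\bE\,\xi(R_j),\qquad\partial_{q_j}f=-\frac1{2k}\bE R_j .
\end{equation}
By continuity, for all values of the parameters,
\begin{equation}\label{eq:lip}
|f(P;t,q)-f(P;t',q')|\le\frac12\Big(\xi(1)|t-t'|+\av_j|q_j-q_j'|\Big).
\end{equation}
With \eqref{eq:ends} this gives
\begin{equation}\label{eq:lipzeta}
|\px_N(P,\zeta)-\px_N(P,\zeta')|\le\xi''(1)\int_0^1|\zeta(s)-\zeta'(s)|\,ds,
\end{equation}
first for measures with rational weights, and then for all finitely supported measures by continuity in the weights.

The next lemma compares $P$ with its restrictions. On its right-hand sides, $\bP$ and $\bE_\si$ refer to $(P;t,q)$.

\begin{lemma}\label{lem:compare}
Let $C$ be a Borel set. Then
\begin{equation}\label{eq:drop}
f(P|_C;t,q)\le f(P;t,q)+\frac1N\log\bP(\si\in C).
\end{equation}
For any other parameters $(t',q')$, with corresponding $a'$ and $b_l'$,
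\begin{align}
f(P|_C;t',q')-f(P;t,q)\le{}&\frac12\sup_{\si\in C}\av_j\bE_\si\big[(t-t')\xi(R_j)-(q_j'-q_j)R_j\big]\notag\\
&+\frac12\Big(\xi(1)(a'-a)^2+\sum_l(b_l'-b_l)^2\Big).\label{eq:step}
\end{align}
\end{lemma}

\begin{proof}
We may assume $P(C)>0$. Let $U'$ and $X_j'$ correspond to $(P|_C;t',q')$, and put $D_j=X_j'-X_j$. Then $e^{D_{k-1}}=\bE[\mathbf 1_C(\si)e^{U'-U}\mid\fx_{k-1}]$. By \eqref{eq:rec} and Jensen's inequality,
\[
e^{D_{j-1}}=\big(\bE[e^{jD_j/k}\mid\fx_{j-1}]\big)^{k/j}\le\bE[e^{D_j}\mid\fx_{j-1}].
\]
Hence
\[
\e D_0\le\log\e e^{D_0}\le\log\bE\big[\mathbf 1_C(\si)e^{U'-U}\big].
\]
Taking $U'=U$ gives \eqref{eq:drop}.

In general, the right side is at most $\sup_{\si\in C}\log\bE_\si e^{U'-U}$. Write $\Xi=\av_j\bE_\si\xi(R_j)$ and $T_l=k^{-1}\sum_{j\ge l}\bE_\si R_j$. Since $U'-U$ is linear in $\omega$, both parts of Lemma \ref{lem:cond} give
\begin{align*}
\frac1N\log\bE_\si e^{U'-U}\le{}&(a'-a)a(\xi(1)-\Xi)+\frac{\xi(1)}2(a'-a)^2\\
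&+\sum_l\Big[(b_l'-b_l)b_l(1-T_l)+\frac12(b_l'-b_l)^2\Big].
\end{align*}
Use $(x'-x)x=\frac12(x'^2-x^2)-\frac12(x'-x)^2$ and $\sum_l(b_l'^2-b_l^2)T_l=\av_j(q_j'-q_j)\bE_\si R_j$. The terms not involving $\Xi$ or $T_l$ add up to $\frac12((t'-t)\xi(1)+q'_{k-1}-q_{k-1})$, which cancels against the normalization of $f$. Since $\Xi\le\xi(1)$ and $T_l\le1$, we obtain \eqref{eq:step}.
\end{proof}

\begin{lemma}\label{lem:merge}
For finite measures $P_1,\dots,P_L$,
\[
f\Big(\sum_iP_i;t,q\Big)\le\max_if(P_i;t,q)+\frac{k\log L}N+\sqrt{\frac{2(\xi(1)+q_0)\log L}N}.
\]
\end{lemma}

\begin{proof}
Discard the zero measures. Let $X_j^i$ correspond to $P_i$, and $X_j$ to the sum. We claim that
\[
e^{(j+1)X_j/k}\le\sum_ie^{(j+1)X_j^i/k}.
\]
For $j=k-1$ this is an equality. To pass from $j$ to $j-1$, raise both sides to the power $j/(j+1)$, use the subadditivity of this power, and integrate in $z_j$. For $j=0$ the claim gives $X_0\le\max_iX_0^i+k\log L$. Each $X_0^i$ is a Lipschitz function of $(g,z_0)$ with constant $\sqrt{N(\xi(1)+q_0)}$, so Gaussian concentration bounds the expected maximum as stated.
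\end{proof}

\section{Concentration of the overlap}\label{sec:conc}

Call $(t,q)$ \emph{admissible} if $b_j\ge1/k$ for all $j$ and $q_{k-1}\le1+\xi'(1)$.

\begin{proposition}\label{prop:conc}
There is $N_1=N_1(\xi,k)$ such that the following holds for all $N\ge N_1$, all $d$ and $P$, and all admissible $(t,q)$. There is a Borel map $\pi:S_N^d\to\kx\cap[0,1]^k$ with
\[
\av_j\bE|R_j-\pi_j(\si)|\le\frac6{\sqrt k}.
\]
\end{proposition}

\begin{proof}
In this proof $o(1)$ denotes a quantity that tends to zero as $N\to\infty$, at a rate depending only on $\xi$ and $k$. Matrix norms are Frobenius norms.

We begin by realizing $\bP$ through a diffusion. For $0\le j\le k-2$, let $I_j=(q_j,q_{j+1}]$ and set $m(s)=(j+1)/k$ on $I_j$. Given $g$, let $\Psi$ solve
\[
\partial_s\Psi+\frac12\big(\Delta\Psi+m(s)|\nabla\Psi|^2\big)=0,\qquad\Psi(q_{k-1},y)=\log\int e^{aH_N(\si)+\langle\si,y\rangle}P(d\si)
\]
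on $[q_0,q_{k-1}]$. Its spatial derivatives of every positive order are bounded. Let $W$ be an independent Brownian motion in $\rz^d$, and let
\[
dY_s=m(s)\nabla\Psi(s,Y_s)\,ds+dW_s,\qquad Y_{q_0}=b_0z_0 .
\]
Let $\gx_s$ be generated by $g$ and by $Y$ up to time $s$. Given the whole path, draw $\si$ with probability proportional to $\exp(aH_N(\si)+\langle\si,Y_{q_{k-1}}\rangle)P(d\si)$. On each $I_j$, the process $Y$ is the Doob transform of Brownian motion by $e^{m\Psi}$. Hence, if we define the $z_l$ by $Y_{q_j}=\sum_{l\le j}b_lz_l$, then $(\si,\omega)$ has law $\bP$ and $X_j=\Psi(q_j,Y_{q_j})$. By the Markov property, $\si$ has the same conditional law given $\gx_{q_j}$ as given $\fx_j$.

Put $M_s=\nabla\Psi(s,Y_s)$ and $\chi_s=\nabla^2\Psi(s,Y_s)$. It\^o's formula, applied with the equation for $\Psi$ and its derivatives, gives
\begin{equation}\label{eq:ito}
d\Psi=\frac m2|M|^2ds+\langle M,dW\rangle,\qquad dM=\chi\,dW,\qquad d\chi=-m\chi^2ds+d(\text{martingale}).
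\end{equation}
At the final time $T=q_{k-1}$, the quantities $M_T$ and $\chi_T$ are the conditional mean and covariance of $\si$. So $M_s=\bE[\si\mid\gx_s]$. Moreover, with $\Gamma_s=\operatorname{Cov}(\si\mid\gx_s)$,
\[
\Gamma_s=\bE\Big[\chi_T+\int_s^T\chi_u^2\,du\Bigm|\gx_s\Big],\qquad\chi_s=\bE\Big[\chi_T+\int_s^Tm(u)\chi_u^2\,du\Bigm|\gx_s\Big].
\]
Since $m\ge1/k$, we have $0\preceq\Gamma_s\preceq k\chi_s$. Also $\bE\int\|\chi_s\|^2ds\le\bE|M_T|^2\le N$, and $|I_j|\ge k^{-2}$. The Cauchy--Schwarz inequality now gives
\begin{equation}\label{eq:local}
\frac1{|I_j|}\int_{I_j}\frac{\bE\|\Gamma_s\|}N\,ds\le\frac{k^2}{\sqrt N}=o(1).
\end{equation}
Let $\rho_s=|M_s|^2/N$, a submartingale with values in $[0,1]$, and let $\bar\rho_j$ be its average over $s\in I_j$.

\smallskip
\noindent\emph{Step 1: $R_j$ is close to $\bar\rho_j$.} Given $\gx_{q_j}$, the overlap $R_j$ has mean $\rho_{q_j}$ and second moment $N^{-2}\|\bE[\si\si^{\mathsf T}\mid\gx_{q_j}]\|^2$. For $s\in I_j$, Jensen's inequality and $\|\Gamma_s\|\le N$ give
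\[
\bE R_j^2\le\frac{\bE\|M_sM_s^{\mathsf T}+\Gamma_s\|^2}{N^2}\le\bE\rho_s^2+\frac{3\bE\|\Gamma_s\|}N\le\bE\rho_{q_{j+1}}^2+\frac{3\bE\|\Gamma_s\|}N .
\]
Averaging over $s$ and using \eqref{eq:local},
\[
\bE(R_j-\rho_{q_j})^2\le\bE\rho_{q_{j+1}}^2-\bE\rho_{q_j}^2+o(1).
\]
Next, $|\rho_s-\rho_{q_j}|\le2|M_s-M_{q_j}|/\sqrt N$, so
\[
\bE(\bar\rho_j-\rho_{q_j})^2\le4\big(\bE\rho_{q_{j+1}}-\bE\rho_{q_j}\big).
\]
Both bounds telescope in $j$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:s1}
\sum_{j\le k-2}\bE|R_j-\bar\rho_j|\le3\sqrt k+o(1).
\end{equation}

\noindent\emph{Step 2: $\bar\rho_j$ is close to a function of $\si$.} By \eqref{eq:ito},
\[
X_{j+1}-X_j=\frac{j+1}{2k}\,|I_j|\,N\bar\rho_j+\int_{I_j}\langle M,dW\rangle .
\]
The coefficient of $\bar\rho_j$ is at least $N/(2k^3)$. The stochastic integral has second moment at most $N(1+\xi'(1))$. The left side is a Lipschitz function of $\omega$ with constant $2\sqrt{N(\xi(1)+1+\xi'(1))}$. By Lemma \ref{lem:cond}(i), it is within $O(\sqrt N)$ in $L^2$ of a function of $\si$. Therefore $w_j(\si)=\bE[\bar\rho_j\mid\si]\in[0,1]$ satisfies
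\begin{equation}\label{eq:s2}
\bE\big(\bar\rho_j-w_j(\si)\big)^2=o(1).
\end{equation}

\noindent\emph{Step 3: $w_j$ is almost nondecreasing in $j$.} For $s\le s'$ we have $\rho_{s'}-\rho_s\ge2\langle M_s,M_{s'}-M_s\rangle/N$, and
\[
\bE\langle M_s,M_{s'}-M_s\rangle^2\le\bE\langle M_s,\Gamma_sM_s\rangle\le N\,\bE\|\Gamma_s\| .
\]
So $\bE(\rho_s-\rho_{s'})_+\le2(\bE\|\Gamma_s\|/N)^{1/2}$. For $i<j$, average over $s\in I_i$ and $s'\in I_j$. By \eqref{eq:local} and Jensen's inequality,
\[
\bE(w_i-w_j)_+\le\bE(\bar\rho_i-\bar\rho_j)_+=o(1).
\]

Define $\pi_j=\max_{i\le j}w_i$ for $j\le k-2$, and $\pi_{k-1}=\pi_{k-2}$. By Step 3, $\bE|\pi_j-w_j|=o(1)$ for $j\le k-2$. Together with \eqref{eq:s1}, \eqref{eq:s2} and $|R_{k-1}-\pi_{k-1}|\le2$, this bounds $\av_j\bE|R_j-\pi_j|$ by $3/\sqrt k+2/k+o(1)$.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:hom}}\label{sec:proofs}

Let $q^*\in\kx$ be given by $q_j^*=(j+1)/k^2$. Then $(t,q^*+\xi'(r))$ is admissible for every $r\in\kx\cap[0,1]^k$. We first prove Guerra's bound. Proposition \ref{prop:conc} replaces the positivity principle that is usually needed for odd mixtures.

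\begin{proposition}\label{prop:upper}
For $N\ge N_1(\xi,k)$, every $P$ and every $\zeta$,
\[
F_N(P)\le\px_N(P,\zeta)+\frac{6\xi'(1)}{\sqrt k}+\frac{1+\xi''(1)}k .
\]
\end{proposition}

\begin{proof}
Choose $r$ with $\int_0^1|\zeta(s)-\zeta_r(s)|\,ds\le1/k$. The path $q(t)=q^*+(1-t)\xi'(r)$ is admissible. By \eqref{eq:deriv}, by \eqref{eq:tangent2} with $x=\pi_j(\si)$, and by Proposition \ref{prop:conc},
\[
\frac d{dt}f(P;t,q(t))=\frac12\av_j\bE\big[\xi'(r_j)R_j-\xi(R_j)\big]\le\frac12\av_j\theta(r_j)+\frac{6\xi'(1)}{\sqrt k}.
\]
Integrate over $t$, remove $q^*$ at both ends by \eqref{eq:lip}, and apply \eqref{eq:ends} and \eqref{eq:lipzeta}.
\end{proof}

For the converse we run the interpolation backward from $t=1$ in small steps, and subdivide the space at each step. Let $\Pi=\kx\cap\{0,1/k,\dots,1\}^k$. Fix a multiple $J$ of $k$ so large that $h=1/J$ satisfies
\begin{equation}\label{eq:h}
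\frac h2\big(k\xi(1)+k^2\xi'(1)^2\big)\le\frac{\xi'(1)}{\sqrt k}.
\end{equation}

\begin{lemma}\label{lem:onestep}
There is $N_2=N_2(\xi,k,J)$ such that the following holds for all $N\ge N_2$, all $d$ and $P$, and all admissible $(t,q)$ with $t\ge1/k$. There is a Borel partition $(A_v)_{v\in\Pi}$ of $S_N^d$ such that, for every $v\in\Pi$,
\begin{equation}\label{eq:onestep}
f\big(P|_{A_v};t-h,q+h\xi'(v)\big)+\frac h2\av_j\theta(v_j)\le f(P;t,q)+\frac{15h\xi'(1)}{\sqrt k}.
\end{equation}
\end{lemma}

\begin{proof}
Take $\pi$ from Proposition \ref{prop:conc}, and let
\[
G=\Big\{\si:\av_j\bE_\si|R_j-\pi_j(\si)|\le12/\sqrt k\Big\}.
\]
By Markov's inequality, $\bP(\si\in G)\ge1/2$. For $v\in\Pi$, let $C_v$ be the set of $\si\in G$ with $\lfloor k\pi_j(\si)\rfloor/k=v_j$ for all $j$. These sets partition $G$, and $\av_j\bE_\si|R_j-v_j|\le13/\sqrt k$ on $C_v$.

Apply \eqref{eq:step} with $C=C_v$, $t'=t-h$ and $q'=q+h\xi'(v)$. By \eqref{eq:tangent2} with $x=r=v_j$,
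\[
\xi(R_j)-\xi'(v_j)R_j\le-\theta(v_j)+2\xi'(1)|R_j-v_j|
\]
does not follow directly, so we argue from the Lipschitz bound instead: the left side is a $2\xi'(1)$-Lipschitz function of $R_j\in[-1,1]$ that equals $-\theta(v_j)$ at $R_j=v_j$, and this proves the displayed inequality. The first term on the right of \eqref{eq:step} is therefore at most
\[
-\frac h2\av_j\theta(v_j)+\frac{13h\xi'(1)}{\sqrt k}.
\]
For the second term, $t\ge1/k$ gives $(a'-a)^2\le kh^2$. Also $b_l\ge1/k$ gives
\[
0\le b_l'-b_l\le kh\big(\xi'(v_l)-\xi'(v_{l-1})\big),\qquad v_{-1}=0,
\]
so $\sum_l(b_l'-b_l)^2\le k^2h^2\xi'(1)^2$. By \eqref{eq:h}, the set $C_v$ satisfies \eqref{eq:onestep} with $14$ in place of $15$.

It remains to assign the points outside $G$. By \eqref{eq:drop},
\[
f(P|_{G^c};t,q)\le f(P;t,q)-\frac{\log2}N .
\]
Repeat the construction with $P|_{G^c}$ in place of $P$, keeping only points of $G^c$. Continue in this way for $L=\lceil N\xi(1)\rceil$ rounds, stopping early if the remaining set is $P$-null. The value of $f(\,\cdot\,;t,q)$ decreases from round to round. So every piece produced, with its label $v$, satisfies \eqref{eq:onestep} with the constant $14$ and with the original $P$ on the right. The set $B$ that remains is either null or satisfies, by \eqref{eq:lip},
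\[
f(P|_B;t-h,q)\le f(P;t,q)-\frac{L\log2}N+\frac{h\xi(1)}2\le f(P;t,q).
\]
We give it the label $v=0$. Let $A_v$ be the union of the pieces with label $v$. There are at most $L+1$ of them. By Lemma \ref{lem:merge}, taking the union costs $O(\sqrt{\log N/N})$, which is at most $h\xi'(1)/\sqrt k$ for large $N$.
\end{proof}

\begin{proposition}\label{prop:lower}
For $N\ge N_2$ and every $P$, there is a partition of $S_N^d$ into at most $|\Pi|^J$ Borel cells with the following property. For each cell $A$ there is $r\in\kx\cap[0,1]^k$ such that
\[
\px_N(P|_A,\zeta_r)\le F_N(P)+\frac{15\xi'(1)}{\sqrt k}+\frac{\xi(1)+2}{2k}.
\]
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:onestep} at $(1,q^*)$. Apply it again to the restriction of $P$ to each cell, at the new parameters of that cell, and continue until $t=1/k$. Null cells need no subdivision. This takes $J-J/k$ steps. The parameters stay admissible, since each step adds to $q$ an element of $\kx$ bounded by $h\xi'(1)$.

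A final cell $A$ has a sequence of labels $v^1,v^2,\dots$, which we complete with zeros to length $J$. Summing \eqref{eq:onestep} along this sequence gives
\[
f\Big(P|_A;\frac1k,\,q^*+\frac1J\sum_i\xi'(v^i)\Big)+\frac1{2J}\sum_i\av_j\theta(v_j^i)\le f(P;1,q^*)+\frac{15\xi'(1)}{\sqrt k}.
\]
Define $r\in\kx\cap[0,1]^k$ by $\xi'(r_j)=J^{-1}\sum_i\xi'(v_j^i)$. By \eqref{eq:tangent},
\[
\frac1J\sum_i\theta(v_j^i)\ge\frac1J\sum_i\big(\xi'(v_j^i)r_j-\xi(r_j)\big)=\theta(r_j).
\]
Use \eqref{eq:lip} to replace the time $1/k$ by $0$ and to remove $q^*$ from both sides. The claim follows from \eqref{eq:ends}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} for polynomial $\xi$]
Choose $k$ so that the errors in Propositions \ref{prop:upper} and \ref{prop:lower} are at most $\eps/2$, and let $n_0=|\Pi|^J$. For $n\ge n_0$, Proposition \ref{prop:lower} shows that the variational expression is at most $F_N(P)+\eps/2$. Conversely, for any partition into $n$ cells, Lemma \ref{lem:merge} at $(t,q)=(1,0)$ gives $F_N(P)\le\max_iF_N(P|_{A_i})+\eps/2$ once $N$ is large in terms of $n$. Apply Proposition \ref{prop:upper} to each cell.
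\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hom} for polynomial $\xi$]
In view of Proposition \ref{prop:upper}, we only need to find $\zeta$ with $\px_N(P,\zeta)\le F_N(P)+\eps$. Take $k$ and $n=n_0$ as above. Some cell $C$ in Proposition \ref{prop:lower} has $P(C)\ge1/n$. Let $r$ be its sequence, and put $q=\xi'(r)$.

Let $O_1,\dots,O_L$ be independent Haar-distributed elements of the group, where $L=\lceil nN\xi'(1)\rceil$. Let $B$ be the complement of $\bigcup_iO_iC$. By transitivity, $P(B)$ has expectation $(1-P(C))^L\le e^{-N\xi'(1)}$. Fix a realization with $P(B)\le e^{-N\xi'(1)}$. Jensen's inequality in \eqref{eq:rec}, and \eqref{eq:lip}, give respectively
\[
f(P|_B;0,q)\le\frac1N\log P(B)\le-\xi'(1),\qquad f(P;0,q)\ge-\frac{\xi'(1)}2 .
\]
By rotation invariance of the $z_j$, we have $f(P|_{O_iC};0,q)=f(P|_C;0,q)$ for all $i$. Since $P\le P|_B+\sum_iP|_{O_iC}$, Lemma \ref{lem:merge} shows that
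\[
f(P;0,q)\le\max\big\{f(P|_C;0,q),\,-\xi'(1)\big\}+O\big(\sqrt{\log N/N}\big).
\]
For large $N$ the lower bound on $f(P;0,q)$ forces the maximum to be attained by the first term. By \eqref{eq:ends}, $\px_N(P,\zeta_r)\le\px_N(P|_C,\zeta_r)+\eps/2\le F_N(P)+\eps$.
\end{proof}

Finally, let $\xi$ be general, and let $\tilde\xi$ be a truncation of its series. By Jensen's inequality, replacing $\xi$ by $\tilde\xi$ changes $F_N(P)$ by at most $(\xi-\tilde\xi)(1)/2$. The second formula in \eqref{eq:ends} does not require $\xi$ to be a polynomial. With \eqref{eq:lip} at $t=0$, it shows that $\px_N(P,\zeta)$ changes by at most $(\xi-\tilde\xi)'(1)$. Both bounds are uniform in $N,d,P,\zeta$. So Theorems \ref{thm:main} and \ref{thm:hom} hold for $\xi$, as do \eqref{eq:lipzeta} and the bound $F_N(P)\le\px_N(P,\zeta)+o(1)$, uniformly in $d,P,\zeta$.

\section{Examples and the proof of Corollary \ref{cor:gs}}\label{sec:examples}

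\begin{example}[The cube, the sphere and trees]
For the uniform measure on $\{\pm1\}^N$, the solution of \eqref{eq:pde} is a sum over coordinates. Thus $\px_N$ does not depend on $N$ and is the usual Parisi functional, and Theorem \ref{thm:hom} recovers the formula of \cite{TalA,Pan14}. The sphere is homogeneous too. So is the set of leaves of a spherically symmetric tree, embedded by assigning orthogonal vectors to the edges, with lengths depending only on the level. The field $H_N$ on this set is a GREM.
\end{example}

\begin{example}[Matrix spaces and codes]
Let $N=n^2$ and $A=\{\sqrt n\,O:O\in O(n)\}$. This set is homogeneous, and the overlap is $n^{-1}\operatorname{Tr}(O_1^{\mathsf T}O_2)$. By Corollary \ref{cor:gs}, its ground state energy is given by the Parisi equation on $n\times n$ matrices, with terminal condition $\sqrt n$ times the nuclear norm. Stiefel manifolds and Grassmannians of any rank are homogeneous as well. So is every binary linear code, viewed as a subgroup of $\{\pm1\}^N$ acting by sign changes. Theorem \ref{thm:main} applies without any symmetry, for instance when $P$ is the Gibbs measure of an arbitrary deterministic Hamiltonian on the cube.
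\end{example}

\begin{example}[One order parameter is not enough]\label{ex:union}
Let $\xi(x)=x^2$, and let $\si_0,\dots,\si_L\in S_N^{L+1}$ be orthogonal. Put $P=P_1+P_2$, where
\[
P_1=\delta_{\si_0},\qquad P_2=\frac{e^{-N/2}}L\sum_{i=1}^L\delta_{\si_i}.
\]
Let $L\to\infty$ with $N$ fixed. By the law of large numbers, $F_N(P)\to N^{-1}\e\log(1+e^{H_N(\si_0)})$, which is $O(N^{-1/2})$. A direct computation gives
\[
\px_N(P_1,\zeta)=\int_0^1(1-s)\zeta(s)\,ds.
\]
For $P_2$, the value $\Phi(0,0)$ is at least the one obtained with $\zeta(s)\equiv0$, and the latter tends to $N/2$. Hence, uniformly in $\zeta$,
\[
\px_N(P_2,\zeta)\ge\int_0^1s(1-\zeta(s))\,ds-o(1).
\]
Now $\px_N(P,\zeta)$ is at least the larger of these two values, and so at least their average. This gives
\[
\inf_\zeta\px_N(P,\zeta)\ge\frac12\int_0^1\min(s,1-s)\,ds-o(1)=\frac18-o(1).
\]
So Guerra's bound is not sharp for $P$.
\end{example}

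\begin{remark}\label{rem:limit}
Let $(P_N)$ be invariant probability measures on homogeneous sets, and suppose that $\px_N(P_N,\zeta)$ has a limit $\px(\zeta)$ for each $\zeta$. By \eqref{eq:lipzeta} the convergence is uniform in $\zeta$, so $F_N(P_N)\to\inf_\zeta\px(\zeta)$. Theorem \ref{thm:hom} also has a consequence that does not mention \eqref{eq:pde}. The product $P_N^{\otimes n}$ is homogeneous and has the same Parisi functional as $P_N$. Hence $F_{nN}(P_N^{\otimes n})-F_N(P_N)\to0$ as $N\to\infty$, uniformly in $n$.
\end{remark}

\begin{proof}[Proof of Corollary \ref{cor:gs}]
Let $\beta=K\ge1$ and $\eta=\beta^{-2}$. Write $F^\beta$ and $\px^\beta$ for $\beta^{-1}F_N$ and $\beta^{-1}\px_N$, computed for the mixture $\beta^2\xi$. The relation $\gamma(s)=\beta\zeta(s)$, $s<1$, matches the measures $\zeta$ with the step functions $\gamma\le\beta$. By scaling, $\px^\beta(P,\zeta)$ is given by the same formula as $\qx_N(A,\gamma)$, but with terminal condition
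\[
T_P(y)=\frac1\beta\log\int e^{\beta\langle\si,y\rangle}P(d\si)\qquad\text{in place of}\qquad T_A(y)=\sup_{\si\in A}\langle\si,y\rangle .
\]

Say that a measure $P$ of mass at most one is \emph{dense} on a Borel set $A$ if it is carried by $A$ and gives mass at least $(\eta/3)^N$ to every closed ball of radius $\eta\sqrt N$ centered in $A$. A maximal $\eta\sqrt N$-separated subset of $A$, which we call a net, has at most $(3/\eta)^N$ points. So the uniform measure on a net is dense on $A$. If $A$ is homogeneous, all these balls have the same invariant measure, and the invariant measure is therefore dense on $A$ as well.

We claim that, whenever $P$ is dense on $A$,
\begin{equation}\label{eq:zero}
|\GS_N(A)-F^\beta(P)|\le\kappa(\beta),\qquad|\qx_N(A,\gamma)-\px^\beta(P,\zeta)|\le\kappa(\beta),
\end{equation}
where $\kappa(\beta)\to0$ as $\beta\to\infty$ and $\kappa$ does not depend on $N,A,P,\gamma$.

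For the first bound, $\e(H_N(\si)-H_N(\tau))^2\le\xi'(1)|\si-\tau|^2$. Dudley's entropy bound then gives
\[
\e\sup_{|\si-\tau|\le\eta\sqrt N}|H_N(\si)-H_N(\tau)|\le C(\xi)N\eta\sqrt{\log(3/\eta)} .
\]
Restricting the integral to a ball around a near maximizer, we get
\[
0\le\GS_N(A)-F^\beta(P)\le C(\xi)\eta\sqrt{\log(3/\eta)}+\beta^{-1}\log(3/\eta).
\]
For the second bound, the same restriction gives
\[
0\le T_A(y)-T_P(y)\le\eta\sqrt N|y|+N\beta^{-1}\log(3/\eta).
\]
Let $\Phi_A$ and $\Phi_P$ be the solutions with terminal conditions $T_A$ and $T_P$. Let $Y$ be the diffusion
\[
dY=\xi''\gamma\nabla\Phi_A\,ds+\sqrt{\xi''}\,dW,\qquad Y_0=0.
\]
Jensen's inequality at each Cole--Hopf step shows that
\[
0\le\Phi_A(0,0)-\Phi_P(0,0)\le\e(T_A-T_P)(Y_1).
\]
Since $|\nabla\Phi_A|\le\sqrt N$ and $\gamma\le\beta$, we have $\e|Y_1|\le\sqrt N(\sqrt{\xi'(1)}+\beta\xi'(1))$. As $\eta=\beta^{-2}$, this proves \eqref{eq:zero}.

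Now take $K=\beta$ so large that $2\kappa(\beta)+1/\beta\le\eps/2$. We apply the results of Section \ref{sec:proofs} to $\beta^2\xi$ with error $1$, which is an error $1/\beta$ for $F^\beta$ and $\px^\beta$. For homogeneous $A$, the claim follows from \eqref{eq:zero} and Theorem \ref{thm:hom}.

For general $A$, let $P$ be uniform on a net of $A$. Theorem \ref{thm:main} gives a partition of the net into $n$ cells, with $n$ depending only on $\xi$ and $\beta$, on each of which $\inf_\zeta\px^\beta\le F^\beta(P)+1/\beta$. Extend it to a Borel partition $A_1,\dots,A_n$ of $A$ by assigning each point to a nearest point of the net. Then $P|_{A_i}$ is dense on $A_i$, and \eqref{eq:zero} gives
\[
\max_i\inf_{\gamma\le K}\qx_N(A_i,\gamma)\le\GS_N(A)+\eps/2.
\]
Conversely, take any Borel partition of $A$ into $n$ cells, and choose a dense measure on each nonempty cell. By \eqref{eq:zero} and Proposition \ref{prop:upper}, we have $\GS_N(A_i)\le\inf_{\gamma\le K}\qx_N(A_i,\gamma)+\eps/2$ for large $N$. Gaussian concentration gives
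\[
\GS_N(A)\le\max_i\GS_N(A_i)+\sqrt{2\xi(1)\log n/N},
\]
and the last term is at most $\eps/2$ for large $N$.
\end{proof}

\end{document}
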